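\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,url}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bfb}{\boldsymbol{b}}
\newcommand{\bfe}{\boldsymbol{e}}
\newcommand{\bff}{\boldsymbol{f}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\h}{\operatorname{h}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
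\newtheorem{remark}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\title[Irreducibility of random polynomial systems]{Irreducibility of random systems of sparse polynomial equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $n\ge2$ Laurent polynomials in $n$ variables with growing supports, whose coefficients are independent copies of a nonconstant integer random variable having a finite moment of some positive order. We prove that, with probability tending to $1$, their common zeros in the algebraic torus are simple and form a single Galois orbit. The result is unconditional, and it covers coefficients in $\{-1,1\}$ and in $\{0,1\}$.

In particular, $n$ forms of degree $d$ with random signs as coefficients typically meet in $d^{n}$ distinct points of $\P^{n}$, all conjugate over $\Q$.
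\end{abstract}

\maketitle

\section{Introduction and statement of results}

Odlyzko and Poonen conjectured that a univariate polynomial of large degree $d$, with random coefficients in $\{0,1\}$ and nonzero constant term, is irreducible with probability tending to $1$ \cite{OP93}. Konyagin showed that it rarely has a factor of degree less than $cd/\log d$ \cite{Kon99}. Bary-Soroker and Kozma proved irreducibility for coefficients uniformly distributed in $\{1,\dots,210\}$ \cite{BK20} and, with Koukoulopoulos, in any set of at least $35$ consecutive integers \cite{BKK23}. Breuillard and Varj\'u treated general laws under the Riemann hypothesis for Dedekind zeta functions \cite{BV19}. See also \cite{BHKP25} for random signs in special degrees, and \cite{BBK26} for recent work on Galois groups.

The subject of this text is the corresponding problem for systems. D'Andrea, Galligo and Sombra proved that the solutions of a system of $n$ integer Laurent polynomials in $n$ variables equidistribute near the unit polycircle when the supports grow, the coefficients stay small and the directional resultants do not vanish \cite{DGS14}. Bayraktar and \c{C}elik applied this to systems with random signs \cite{BC23}. As pointed out in \cite{DGS14}, the result is akin to Bilu's theorem \cite{Bil97}, which concerns a single Galois orbit of small height. This raises the question of how the solutions of a typical system with small coefficients split into Galois orbits.

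For fixed supports and growing coefficients, the question is governed by Hilbert's irreducibility theorem and by the monodromy of the general system, studied by Esterov \cite{Est19}. Charles' arithmetic Bertini theorem \cite{Cha21} lets the degree grow, but with coefficients in exponentially large ranges. For coefficients in $\{-1,1\}$, it is known that one bivariate polynomial is typically irreducible \cite{BK17}, and that $n+1$ polynomials in $n$ variables typically have no common zero \cite{KZ13}. We know of no earlier irreducibility result for square systems of growing degree with bounded coefficients, even a conditional one. The sieve method of \cite{BK20,BKK23} meets an obstacle here. It requires equidistribution modulo subschemes containing up to half of the solutions, whereas a dense system has $d^{n}$ solutions and each equation has only about $d^{n}/n!$ coefficients.

\medskip
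Fix an integer $n\ge2$, a real number $0<\sigma\le1$, and a probability measure $\nu$ on $\Z$ which is not a point mass and satisfies $\sum_{u}|u|^{\tau}\nu(u)<\infty$ for some $\tau>0$. For $d\ge1$, let $\cA_{1},\dots,\cA_{n}$ be subsets of $\Z^{n}$ such that
\begin{equation}\label{eq:supp}
[-\sigma d,\sigma d]^{n}\cap\Z^{n}\subset\cA_{l}\subset[-d,d]^{n},\qquad l=1,\dots,n.
\end{equation}
We consider the random system $\bff=(f_{1},\dots,f_{n})$ given by
\[
f_{l}=\sum_{a\in\cA_{l}}c_{l,a}\,x^{a}\in\Z[x_{1}^{\pm1},\dots,x_{n}^{\pm1}],
\]
where the $c_{l,a}$ are independent with law $\nu$. A solution is \emph{simple} if the Jacobian determinant of the system does not vanish at it.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $n$, $\sigma$ and $\nu$, such that the following holds with probability at least $1-C\,d^{-1/(40n^{2})}$. The solutions in $(\C^{\times})^{n}$ of $f_{1}=\dots=f_{n}=0$ are finite in number, they are all simple, and they form a single orbit under $\operatorname{Gal}(\Qbar/\Q)$.
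\end{theorem}

In other words, the ring $\Q[x_{1}^{\pm1},\dots,x_{n}^{\pm1}]/(f_{1},\dots,f_{n})$ is a number field with high probability. We have not tried to optimize the exponent. Our method does not determine the Galois group of this field, which we expect to be the full symmetric group.

Multiplying an equation by a monomial does not change its solutions in the torus. Hence the theorem applies to the supports $\kappa Q_{l}\cap\Z^{n}$ considered in \cite{DGS14}, for any lattice polytopes $Q_{1},\dots,Q_{n}$ of dimension $n$ and $\kappa\to\infty$. In the dense case with random signs, it gives an arithmetic Bertini theorem with coefficients of absolute value $1$.

\begin{corollary}\label{cor:signs}
Let $F_{1},\dots,F_{n}$ be forms of degree $d$ in $n+1$ variables whose coefficients are independent and uniformly distributed in $\{-1,1\}$. With probability $1-O(d^{-1/(40n^{2})})$, they meet in $d^{n}$ distinct points of $\P^{n}$ that are all conjugate over $\Q$, and the subscheme of $\P^{n}_{\Q}$ defined by $F_{1},\dots,F_{m}$ is integral for every $1\le m\le n$.
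\end{corollary}

\medskip
The proof compares a system with its neighbors. If $u$ and $u+\delta$ are two values charged by $\nu$, then adding to $f_{l}$ a monomial multiple of
\begin{equation}\label{eq:G}
G=\delta\,(x_{1}^{2}-x_{1}-1)
\end{equation}
can turn three coefficients $(u+\delta,u+\delta,u)$ into $(u,u,u+\delta)$. The systems obtained in this way all have the same zeros on $G=0$, over every field.

After some preliminaries in \S\ref{sec:prelim}, we show in \S\ref{sec:small} that a random system has no small Galois orbit. In \S\ref{sec:prime} we show that it has a zero on $G=0$ whose coordinates generate a very large finite field. In \S\ref{sec:gap} we prove a deterministic statement: such a zero forces almost every neighbor to have one orbit containing nearly all of its solutions. Otherwise, a single auxiliary polynomial would vanish on too many orbits. These results are combined in \S\ref{sec:proofs}.

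Several ingredients are adapted from earlier work. The use of lower bounds for heights in \S\ref{sec:small} follows Konyagin \cite{Kon99}, with the theorem of Amoroso and David \cite{AD99} in the role of Dobrowolski's. The comparison with a lazy random walk in \S\ref{sec:prime} comes from Hal\'asz \cite{Hal77} and from Kahn, Koml\'os and Szemer\'edi \cite{KKS95}. The argument of \S\ref{sec:gap} is in the spirit of Mumford's gap principle \cite{Mum65} and of the method of Bombieri, Pila and Heath-Brown \cite{BP89,HB02}.

\section{Heights and anticoncentration}\label{sec:prelim}

This section fixes notation, quotes the Diophantine results that we need, and proves three lemmas on the vanishing of random polynomials.

The letters $c$ and $C$ denote positive constants depending only on $n,\sigma,\nu$, which may change from line to line. We always assume that $d$ is large. Set $\cR=\Z[x_{1}^{\pm1},\dots,x_{n}^{\pm1}]$ and $\T=(\Qbar^{\times})^{n}$. We write $\bfe_{1},\dots,\bfe_{n}$ for the standard basis of $\Z^{n}$ and $|a|$ for the maximum norm of $a\in\Z^{n}$. The \emph{width} of a Laurent polynomial $P$ is the largest norm of its exponents, and $\|P\|_{1}$ is the sum of the absolute values of its coefficients.

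We denote by $Z(P_{1},\dots,P_{m})$ the set of common zeros in $\T$. The degree of a closed subset of $\T$ is the sum of the degrees of the closures in $\P^{n}$ of its irreducible components. By B\'ezout's inequality, intersecting with the zero set of a polynomial of width at most $w$, with $w\ge1$, multiplies this degree by at most $2nw$.

For $\xi\in\T$, put $\deg(\xi)=[\Q(\xi):\Q]$ and $\h(\xi)=\sum_{j}\h(\xi_{j})$, where $\h(\xi_j)$ is the absolute logarithmic Weil height. If $P\in\cR\setminus\{0\}$ has width at most $w$, then
\begin{equation}\label{eq:eval}
\h(P(\xi))\le\log\|P\|_{1}+2w\h(\xi).
\end{equation}
If $K$ is a number field and $y\in K^{\times}$, then
\begin{equation}\label{eq:liouville}
\sum_{\fp}\max(0,\ord_{\fp}y)\log\Nm\fp\le[K:\Q]\h(y),
\end{equation}
the sum being over the prime ideals of $K$. Equality holds if all complex conjugates of $y$ have absolute value at least $1$.

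\begin{theorem}\label{thm:known}
The following statements hold, with constants depending only on $n$.
\begin{enumerate}
\item\label{it:bezout} \textup{(Mart\'inez and Sombra \cite{MS19})} If $P_{1},\dots,P_{n}\in\cR\setminus\{0\}$ have width at most $d$, the sum of the heights of the isolated points of $Z(P_{1},\dots,P_{n})$ is at most $Cd^{n-1}\max_{l}\log\|P_{l}\|_{1}$.
\item\label{it:AD} \textup{(Amoroso and David \cite{AD99})} If $\xi\in\T$ has multiplicatively independent coordinates and is a zero of a nonzero polynomial in $\Q[x_{1},\dots,x_{n}]$ of degree at most $\omega$, then $\h(\xi)\ge c\,\omega^{-1}(\log3\omega)^{-C}$.
\item\label{it:rel} \textup{(see Loher and Masser \cite{LM04})} If $\xi\in\T$ has multiplicatively dependent coordinates, then $\xi^{b}=1$ for some $b\in\Z^{n}$ with $0<|b|\le(2\deg(\xi)(1+\h(\xi)))^{C}$.
\item\label{it:siegel} \textup{(Siegel's lemma \cite[Theorem 2.9.19]{BG06})} If $\xi\in\T$ and $w^{n}\ge2\deg(\xi)$, then $\xi$ is a zero of a nonzero integer polynomial with exponents in $\{0,\dots,w-1\}^{n}$ and coefficients of absolute value at most $w^{n}\exp(w\h(\xi))$.
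\end{enumerate}
\end{theorem}

We say that $\bff$ is \emph{moderate} if its coefficients are bounded by $d^{(n+1)/\tau}$. By Markov's inequality, this fails with probability $O(1/d)$. For a moderate system, and more generally for $n$ polynomials in $\cR$ of width at most $d$ with coefficients bounded by $d^{C}$, every isolated solution satisfies
\begin{equation}\label{eq:size}
\deg(\xi)\le Cd^{n},\qquad\deg(\xi)\h(\xi)\le Cd^{n-1}\log d.
\end{equation}
This follows from B\'ezout's inequality and Theorem \ref{thm:known}\eqref{it:bezout}.

Fix integers $u$ and $\delta\ge1$ such that $q=\min(\nu(u),\nu(u+\delta))$ is positive. A \emph{ternary polynomial on} $S\subset\Z^{n}$ is a nonzero Laurent polynomial with exponents in $S$ and coefficients in $\{-1,0,1\}$.

\begin{lemma}\label{lem:coins}
Let $S\subset\cA_{l}$, and let $\cE$ be a set of Laurent polynomials no two of which differ by $\delta$ times a ternary polynomial on $S$. Then $\Prob(f_{l}\in\cE)\le(1-q)^{\#S}$.
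\end{lemma}

\begin{proof}
A coefficient can be sampled as follows. With probability $2q$ it is a \emph{coin}, that is, uniform on $\{u,u+\delta\}$, and otherwise it follows some other law. Condition on the set of coins in $S$, of cardinality $i$, and on all the remaining coefficients. At most one of the $2^{i}$ outcomes lies in $\cE$, and $\E\,2^{-i}=(1-q)^{\#S}$.
\end{proof}

\begin{definition}
For $w\ge1$, set $S_{w}=\{0,2,\dots,2w-2\}^{n}$. A point $\xi\in\T$ is \emph{$w$-free} if no ternary polynomial on $S_{w}$ vanishes at $\xi$.
\end{definition}

Every point is $1$-free. If $w\le\sigma d/4$ and $\xi$ is $w$-free, then Lemma \ref{lem:coins} gives
\begin{equation}\label{eq:free}
\Prob(f_{l}(\xi)=0)\le\exp(-cw^{n}).
\end{equation}
A lower bound for the height amplifies this estimate.

\begin{lemma}\label{lem:amplify}
Let $w\le\sigma d/4$, and let $\xi$ be a $w$-free point with $\h(\xi)>0$. Then
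\[
\Prob(f_{l}(\xi)=0)\le\exp\Big(-\frac{c\,w^{n}d}{w+(\log d)/\h(\xi)}\Big).
\]
\end{lemma}

\begin{proof}
Choose $j$ with $\h(\xi_{j})\ge\h(\xi)/n$, and set $\ell=\lceil2n^{2}(w+(\log d)/\h(\xi))\rceil$. Let $S$ be the union of the disjoint sets $S_{w}+i\ell\bfe_{j}$ for $0\le i\le\sigma d/(2\ell)$. Then $S\subset\cA_{l}$ and $\#S\ge w^{n}\sigma d/(2\ell)$. By Lemma \ref{lem:coins}, it suffices to show that no ternary polynomial on $S$ vanishes at $\xi$.

Such a polynomial has the form $\sum_{i}P_{i}\,x_{j}^{i\ell}$, where each $P_{i}$ is zero or ternary on $S_{w}$. Since $\xi$ is $w$-free, the numbers $P_{i}(\xi)$ are not all zero. If $\xi_{j}^{\ell}$ were a root of $\sum_{i}P_{i}(\xi)T^{i}$, then Cauchy's bound for the roots, applied at every place, would give
\[
\ell\h(\xi_{j})\le\log2+n\log w+2w\h(\xi).
\]
This contradicts the choice of $\ell$.
\end{proof}

\begin{lemma}\label{lem:cut}
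Let $X\subset\T$ be a closed subset of dimension at most $m<n$, and let $\Omega\subset X$. Suppose that $\Prob(f_{l}(\xi)=0)\le\rho$ for all $l$ and all $\xi\in\Omega$. Then $f_{1},\dots,f_{m+1}$ have a common zero in $\Omega$ with probability at most $C\deg(X)\,d^{m}\rho$.
\end{lemma}

\begin{proof}
For $0\le l\le m$, condition on $f_{1},\dots,f_{l}$. The set $X_{l}=X\cap Z(f_{1},\dots,f_{l})$ has at most $\deg(X)(2nd)^{l}$ irreducible components. Choose a point of $\Omega$ in each component that meets $\Omega$. Except with probability $\deg(X)(2nd)^{l}\rho$, the polynomial $f_{l+1}$ vanishes at none of these points. In that case, each component of $X_{l+1}$ meeting $\Omega$ is properly contained in a component of $X_{l}$ meeting $\Omega$. After $m+1$ such steps no component meets $\Omega$.
\end{proof}

\section{A lower bound for the degree of the solutions}\label{sec:small}

Here we rule out small Galois orbits, together with some degenerate solutions. In this section the constants may also depend on $\beta$.

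\begin{proposition}\label{prop:small}
Let $0<\beta<1$. With probability $1-O(d^{-1/2})$, the set $Z(\bff)$ is finite, and each of its points $\xi$ has multiplicatively independent coordinates and satisfies $G(\xi)\ne0$ and $\deg(\xi)\ge d^{n-\beta}$.
\end{proposition}

\begin{proof}
We exclude four kinds of solutions in turn. We may disregard the systems that are not moderate.

\smallskip\noindent\emph{Step 1: non-isolated solutions and solutions on $G=0$.}
If $Z(\bff)$ is infinite, it contains an irreducible curve of degree at most $(2nd)^{n}$. Some coordinate $x_{j}$ is nonconstant on this curve. It omits at most $Cd^{n}$ values, since the curve has at most $Cd^{n}$ places outside the torus. Hence there is a solution on a hypersurface $x_{j}=i$ with $i$ an integer and $2\le i\le Cd^{n}$.

The points on these hypersurfaces and on $Z(G)$ have height at least $c$. Lemma \ref{lem:amplify} with $w=1$ and Lemma \ref{lem:cut} show that one of them is a solution with probability at most $d^{C}\exp(-cd/\log d)$. From now on all solutions are isolated, and so they satisfy \eqref{eq:size}.

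\smallskip\noindent\emph{Step 2: multiplicatively dependent solutions.}
By Theorem \ref{thm:known}\eqref{it:rel}, such a solution lies on a hypersurface $x^{b}=1$ with $0<|b|\le d^{C}$. By Lemma \ref{lem:cut}, there is a constant $C_{1}$ with the following property. Except with probability $O(1/d)$, no solution on these hypersurfaces is a point $\xi$ such that
\begin{equation}\label{eq:rare}
\Prob(f_{l}(\xi)=0)\le d^{-C_{1}}\quad\text{for all }l.
\end{equation}
Let $k_{0}=\lceil C_{2}\log d\rceil$, with $C_2$ large in terms of $C_1$. If some $\xi_{j}$ has degree greater than $k_{0}$, then Lemma \ref{lem:coins} with $S=\{0,\bfe_{j},\dots,k_{0}\bfe_{j}\}$ gives \eqref{eq:rare}. If some $\xi_{j}$ has degree at most $k_{0}$ and is not a root of unity, then $\h(\xi)\ge c/k_{0}^{2}$ by Dobrowolski's theorem \cite{Dob79}, and \eqref{eq:rare} follows from Lemma \ref{lem:amplify} with $w=1$.

There remain at most $(\log d)^{C}$ points, whose coordinates are roots of unity of degree at most $k_{0}$. The Erd\H{o}s--Littlewood--Offord inequality \cite{Erd45}, applied to the coins, shows that each is a zero of $f_{1}$ with probability $O(d^{-n/2})$. Their total contribution is $O(d^{-1/2})$, because $n\ge2$.

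\smallskip\noindent\emph{Step 3: solutions that are not free.}
Set $\gamma=\beta/(2n^{2})$ and $W=\lfloor d^{1-\gamma}\rfloor$. Consider a solution $\xi$ with multiplicatively independent coordinates which is not $W$-free. For some $w<W$, it is $w$-free and lies on $Z(P)$ for a ternary polynomial $P$ on $S_{w+1}$. Theorem \ref{thm:known}\eqref{it:AD} gives $\h(\xi)\ge c\,w^{-1}(\log d)^{-C}$. For any point with these properties, Lemma \ref{lem:amplify} gives
\[
\Prob(f_{l}(\xi)=0)\le\exp\big(-c\,w^{n}d^{\gamma}(\log d)^{-C}\big).
\]
There are at most $3^{(w+1)^{n}}$ choices for $P$. Applying Lemma \ref{lem:cut} to each $Z(P)$ and summing over $P$ and $w$, we find that such a solution exists with probability at most $\exp(-d^{\gamma/2})$.

\smallskip\noindent\emph{Step 4: free solutions of small degree.}
Let $\xi$ be a $W$-free solution of degree $k<d^{n-\beta}$, and let $w$ be the least integer with $w^{n}\ge2k$. Then $w^{n}\le Ck$ and $w\le Cd^{1-\beta/n}$. By Theorem \ref{thm:known}\eqref{it:siegel} and \eqref{eq:size}, the point $\xi$ is a zero of a nonzero integer polynomial with exponents in $\{0,\dots,w-1\}^{n}$ and coefficients bounded by
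\[
\exp\big(C(1+wd^{n-1}/k)\log d\big).
\]
The number of such polynomials, for all values of $k$ together, is at most $\exp(Cd^{n-\beta/n}\log d)$. By \eqref{eq:free} and Lemma \ref{lem:cut}, the zero set of a given one contains a $W$-free solution with probability at most
\[
d^{C}\exp(-cW^{n})\le\exp(-cd^{n-\beta/(2n)}).
\]
A union bound finishes the proof.
\end{proof}

\section{Common zeros over a large finite field}\label{sec:prime}

The $n+1$ equations $f_{1}=\dots=f_{n}=G=0$ typically have no solution in characteristic zero. We show that they typically have one generating a finite field of nearly the largest possible size. For the rest of the text, we set
\begin{equation}\label{eq:param}
\alpha=\frac{1}{20n},\qquad r=\lfloor d^{1-4\alpha}\rfloor,\qquad W=\lfloor d^{1-\alpha/(2n)}\rfloor,
\end{equation}
and we denote by $\varphi=(1+\sqrt5)/2$ the golden ratio. Since $\varphi^{2}>2$, neither $\varphi^{2}$ nor its conjugate is a root of a nonzero polynomial with coefficients in $\{-1,0,1\}$.

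We write $\Jac(P_{1},\dots,P_{n})$ for the Jacobian determinant.

\begin{remark}\label{rem:etale}
Let $\fm$ be a maximal ideal of $\cR$ containing $P_{1},\dots,P_{n}$ but not their Jacobian determinant. Then $\cR_{\fm}/(P_{1},\dots,P_{n})$ is a local ring of an \'etale $\Z$-algebra. Hence it is the localization, at a prime ideal, of the ring of integers of $\Q(\xi)$, for a simple solution $\xi$ of $P_{1}=\dots=P_{n}=0$.
\end{remark}

\begin{definition}\label{def:adapted}
A maximal ideal $\fm\subset\cR$ is \emph{adapted} to $\bff$ if:
\begin{enumerate}
\item\label{ad:1} it contains $f_{1},\dots,f_{n},G$, and the ring $\cR_{\fm}/(f_{1},\dots,f_{n},G)$ is finite;
\item\label{ad:2} it does not contain $\Jac(f_{1},\dots,f_{n-1},G)$;
\item\label{ad:3} it does not contain $x^{b}-1$ for any $b$ with $0<|b|\le r$;
\item\label{ad:4} $\log\#(\cR/\fm)\ge d^{n-\alpha}$.
\end{enumerate}
\end{definition}

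\begin{proposition}\label{prop:prime}
With probability $1-O(d^{-\alpha/(2n)})$, the system $\bff$ is moderate and has an adapted ideal.
\end{proposition}

We first solve all the equations but one in characteristic zero.

\begin{lemma}\label{lem:golden}
With probability $1-O(1/d)$, the system $f_{1}=\dots=f_{n-1}=G=0$ has a simple solution which is $W$-free.
\end{lemma}

\begin{proof}
We claim that, with high probability, all solutions are $W$-free. A solution that is not $W$-free is, for some $w<W$, a $w$-free point of $Z(G,P)$ with $P$ ternary on $S_{w+1}$. Only even powers of $x_{1}$ occur in $P$, so $P$ vanishes identically on neither component of $Z(G)$. Thus $\dim Z(G,P)\le n-2$. The points of $Z(G)$ have height at least $\h(\varphi)$. By Lemmas \ref{lem:amplify} and \ref{lem:cut}, the claim fails with probability at most
\[
\sum_{1\le w<W}3^{(w+1)^{n}}d^{C}\exp\Big(-\frac{c\,w^{n}d}{w+\log d}\Big)=O(1/d).
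\]

It remains to find a simple solution. Put $x'=(x_{2},\dots,x_{n})$ and $g_{l}=f_{l}(\varphi,x')$ for $l<n$. Let $z_{l}$ be the constant term of $g_{l}$, and $z_{l,j}$ its coefficient of $x_{j}$. All the coefficients of the $g_{l}$ are independent. By Lemma \ref{lem:coins}, applied to the even powers of $x_{1}$, the atoms of $z_{l}$ and $z_{l,j}$ have mass at most $\rho=\exp(-cd)$. By the Schwartz--Zippel lemma, a nonzero polynomial of degree $m$ in these variables vanishes with probability at most $m\rho$.

Let $\Delta$ be the Jacobian determinant of $g_{1},\dots,g_{n-1}$ with respect to $x'$. Its value at $(1,\dots,1)$ is a polynomial in the $z_{l,j}$ whose top degree part is $\det(z_{l,j})$. So $\Delta\ne0$ except with probability $n\rho$. Condition on all the coefficients of the $g_l$ except the $z_{l}$, and assume that $\Delta\ne0$. The functions $\psi_{l}=g_{l}-z_{l}$ are then algebraically independent.

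Let $v$ be one of the functions $x_{2}^{\pm1},\dots,x_{n}^{\pm1},1/\Delta$. The $\binom{m+n}{n}$ monomials of degree at most $m$ in $\psi_{1},\dots,\psi_{n-1},v$ span a space of dimension $O((dm)^{n-1})$. Hence there is a nontrivial relation $\sum_{i}Q_{i}(\psi)v^{i}=0$ of degree $O(d^{n-1})$. Let $Q$ be the product, over all $v$, of the leading coefficients in $v$ of these relations. After inverting $Q(\psi)$, the ring $\Qbar[x_{2}^{\pm1},\dots,x_{n}^{\pm1},1/\Delta]$ becomes integral over $\Qbar[\psi][1/Q(\psi)]$.

Except with probability $O(d^{n-1}\rho)$, we have $Q(-z_{1},\dots,-z_{n-1})\ne0$. The lying-over theorem then gives a point $\xi'$ of the torus with $\psi_{l}(\xi')=-z_{l}$ for all $l<n$ and $\Delta(\xi')\ne0$. The point $(\varphi,\xi')$ is a simple solution.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prime}]
Condition on $f_{1},\dots,f_{n-1}$. We may assume that their coefficients are bounded by $d^{(n+1)/\tau}$ and that there is a solution $\xi$ as in Lemma \ref{lem:golden}. Set
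\[
K=\Q(\xi),\qquad k=[K:\Q],\qquad y=f_{n}(\xi).
\]
By \eqref{eq:size} we have $k\le Cd^{n}$ and $\h(\varphi)\le\h(\xi)\le Cd^{n}$. We will show that $y$ has many prime divisors, counted with their weights, and that the unsuitable primes account for few of them.

\smallskip\noindent\emph{Step 1: the conjugates of $y$ are not small.}
Fix an embedding of $K$ in $\C$. For a suitable sign we have $|\xi_{1}^{\pm1}|=\varphi$. With this sign, let $S=\{\pm2i\,\bfe_{1}\mid2\le i\le\sigma d/2\}$. The value at $\xi$ of a ternary polynomial on $S$ has absolute value at least
\[
\varphi^{4}\big(1-\varphi^{-2}-\varphi^{-4}-\cdots\big)=\varphi^{2}>2.
\]
By Lemma \ref{lem:coins}, $\Prob(|y|<1)\le\exp(-cd)$. Hence all conjugates of $y$ have absolute value at least $1$, except with probability $k\exp(-cd)$.

\smallskip\noindent\emph{Step 2: the height of $y$ is large.}
Choose $j$ with $\h(\xi_{j})\ge\h(\xi)/n$. Let $\ell=\lceil2n(\log3)/\h(\varphi)\rceil$ and $z=\xi_{j}^{\ell}$, so that $\h(z)\ge2\log3$. Let $P$ be a univariate polynomial of degree $i$ with coefficients in $\{-1,0,1\}$. Then $|P(z)|_{v}=|z|_{v}^{i}$ at the finite places with $|z|_{v}>1$, and $|P(z)|_{v}\ge|z|_{v}^{i}/2$ at the infinite places with $|z|_{v}\ge3$. Therefore
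\[
\h(P(z))\ge i\,(\h(z)-\log3)-\log2\ge i\h(z)/2-\log2.
\]
Take $S=\{i\ell\,\bfe_{j}\mid\sigma d/(2\ell)\le i\le\sigma d/\ell\}$. By the last inequality, the value at $\xi$ of $\delta$ times a ternary polynomial on $S$ has height at least $cd\h(\xi)$. So it is not the difference of two numbers of height less than $c_{1}d\h(\xi)$, if $c_{1}>0$ is a small constant. By Lemma \ref{lem:coins}, we have $\h(y)\ge c_{1}d\h(\xi)$ except with probability $\exp(-cd)$.

Together with Step 1 and the equality case of \eqref{eq:liouville}, this shows that, with probability $1-O(1/d)$, we have $y\ne0$ and
\begin{equation}\label{eq:total}
\sum_{\fp}\max(0,\ord_{\fp}y)\log\Nm\fp\ge c_{1}kd\h(\xi).
\end{equation}

\smallskip\noindent\emph{Step 3: the unsuitable primes contribute little.}
Let $\cP$ be the set of primes $\fp$ of $K$ such that either $\log\Nm\fp<d^{n-\alpha}$, or one of the numbers
\[
\xi_{1},\dots,\xi_{n},\qquad\Jac(f_{1},\dots,f_{n-1},G)(\xi),\qquad\xi^{b}-1\quad(0<|b|\le r)
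\]
is not a unit at $\fp$. These numbers are nonzero. Indeed, $\xi$ is simple, and a relation $\xi^{b}=1$ would give $\xi^{2b}=1$, which is impossible because $\xi$ is $W$-free and $r<W$. Their heights are at most $d^{C}$. It follows that
\begin{equation}\label{eq:P}
\sum_{\fp\in\cP}\log\Nm\fp\le\exp(2d^{n-\alpha}).
\end{equation}
The set $\cP$ does not depend on $f_{n}$.

By \eqref{eq:eval} and \eqref{eq:liouville}, there is an integer $i_{0}\le d^{C}$ such that $\ord_{\fp}y\le i_{0}$ for all $\fp$ whenever $\bff$ is moderate and $y\ne0$. For $y'\in K$, define
\[
\Sigma(y')=\sum_{\fp\in\cP}\sum_{i=1}^{i_{0}}\mathbf{1}_{\ord_{\fp}y'\ge i}\,\log\Nm\fp .
\]
Put $\lambda=\nu(u)\nu(u+\delta)\le1/4$. Let $\varepsilon_{a}$, $a\in S_{W}$, be independent variables equal to $1$ and to $-1$ with probability $\lambda/2$ each, and to $0$ otherwise. Set
\[
y^{*}=\delta\sum_{a\in S_{W}}\varepsilon_{a}\xi^{a}.
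\]
We claim that, for all $\fp$ and $i$,
\begin{equation}\label{eq:lazy}
\Prob(\ord_{\fp}y\ge i)\le\Prob(\ord_{\fp}y^{*}\ge i).
\end{equation}

To see this, condition on the $c_{n,a}$ with $a\notin S_{W}$. The classes of the $\xi^{a}$, $a\in S_{W}$, generate a finite subgroup $\Gamma$ of $K/\fp^{i}\cO_{K,\fp}$. The Fourier transform of $\nu$ satisfies $|\widehat{\nu}(t)|^{2}\le1-2\lambda(1-\cos\delta t)$, and so $|\widehat{\nu}(t)|\le1-\lambda+\lambda\cos\delta t$. By Fourier inversion, $\sum_{a\in S_{W}}c_{n,a}\xi^{a}$ takes any given value in $\Gamma$ with probability at most
\[
\frac{1}{\#\Gamma}\sum_{\chi\in\widehat{\Gamma}}\ \prod_{a\in S_{W}}\big(1-\lambda+\lambda\operatorname{Re}\chi(\delta\xi^{a})\big).
\]
This is exactly the probability that $y^{*}$ vanishes in $\Gamma$, which proves \eqref{eq:lazy}.

If $y^{*}\ne0$, then \eqref{eq:eval} and \eqref{eq:liouville} give $\Sigma(y^{*})\le k\h(y^{*})\le CkW\h(\xi)$. Since $\xi$ is $W$-free, $y^{*}$ vanishes only when all the $\varepsilon_{a}$ do. This has probability $(1-\lambda)^{W^{n}}\le\exp(-cd^{n-\alpha/2})$. Using \eqref{eq:lazy} and \eqref{eq:P}, we obtain
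\[
\E\,\Sigma(y)\le\E\,\Sigma(y^{*})\le CkW\h(\xi)+i_{0}\exp(2d^{n-\alpha}-cd^{n-\alpha/2})\le CkW\h(\xi).
\]
By Markov's inequality, $\Sigma(y)<c_{1}kd\h(\xi)$ except with probability $O(W/d)=O(d^{-\alpha/(2n)})$.

\smallskip\noindent\emph{Step 4: conclusion.}
Comparing the last bound with \eqref{eq:total}, we find, with the required probability, a prime $\fp\notin\cP$ dividing $y\ne0$. Evaluation at $\xi$ maps $\cR$ to $\cO_{K,\fp}$. Let $\fm$ be the preimage of the maximal ideal. It satisfies conditions \eqref{ad:2} and \eqref{ad:3} of Definition \ref{def:adapted}, by the definition of $\cP$. By Remark \ref{rem:etale}, evaluation at $\xi$ identifies $\cR_{\fm}/(f_{1},\dots,f_{n-1},G)$ with $\cO_{K,\fp}$. Conditions \eqref{ad:1} and \eqref{ad:4} follow.
\end{proof}

\section{A gap principle for neighboring systems}\label{sec:gap}

There is no randomness in this section. Let
\[
B=\{b\in3\Z^{n}\mid0\le b_{j}\le r\text{ for all }j\},\qquad N=\#B\ge cr^{n}.
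\]
For $\bfb=(b^{(1)},\dots,b^{(n)})\in B^{n}$, the corresponding \emph{neighbor} of $\bff$ is the system $\bff^{\bfb}$ given by
\[
f_{l}^{\bfb}=f_{l}+G\,x^{b^{(l)}},\qquad l=1,\dots,n.
\]

\begin{proposition}\label{prop:gap}
There is a constant $C_{0}$ with the following property. Let $\bff$ be a moderate system having an adapted ideal. Then, for all but $O(d^{-1/2}N^{n})$ elements $\bfb\in B^{n}$, the system $\bff^{\bfb}$ has a simple solution $\zeta$ such that at most $C_{0}d^{n-\alpha}$ of its isolated solutions outside $Z(G)$ are not conjugate to $\zeta$.
\end{proposition}

Fix $\bff$ as in the proposition and an adapted ideal $\fm$. Set
\[
I=(f_{1},\dots,f_{n},G)\cR_{\fm},\qquad s=\log\#(\cR_{\fm}/I)\ge d^{n-\alpha}.
\]
The ideal $I$ does not change when $\bff$ is replaced by a neighbor. Call $\bfb$ \emph{regular} if $\Jac(\bff^{\bfb})\notin\fm$. For regular $\bfb$, Remark \ref{rem:etale} shows that $\cO_{\bfb}=\cR_{\fm}/(\bff^{\bfb})$ is the local ring of $\Q(\zeta_{\bfb})$ at a prime ideal, for a simple solution $\zeta_{\bfb}$ of $\bff^{\bfb}$. Moreover
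\begin{equation}\label{eq:local}
I\cO_{\bfb}=G(\zeta_{\bfb})\cO_{\bfb},\qquad\log\#\big(\cO_{\bfb}/G(\zeta_{\bfb})\cO_{\bfb}\big)=s.
\end{equation}
In particular, $G(\zeta_{\bfb})\ne0$.

\begin{lemma}\label{lem:regular}
All but at most $N^{n-1}$ elements of $B^{n}$ are regular. If $\bfb$ is regular, then $\deg(\zeta_{\bfb})\ge cd^{n-\alpha}$.
\end{lemma}

\begin{proof}
Modulo $\fm$ we have $\mathrm{d}f_{l}^{\bfb}=\mathrm{d}f_{l}+x^{b^{(l)}}\mathrm{d}G$. Hence $\Jac(\bff^{\bfb})$ is, modulo $\fm$, an affine function of $x^{b^{(1)}},\dots,x^{b^{(n)}}$. The coefficient of $x^{b^{(n)}}$ is $\Jac(f_{1},\dots,f_{n-1},G)$, which is not in $\fm$. The monomials $x^{b}$, $b\in B$, are distinct modulo $\fm$. So, for given $b^{(1)},\dots,b^{(n-1)}$, at most one value of $b^{(n)}$ fails to be regular.

For regular $\bfb$, we combine \eqref{eq:local}, \eqref{eq:liouville}, \eqref{eq:eval} and \eqref{eq:size} to get
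\[
d^{n-\alpha}\le s\le\deg(\zeta_{\bfb})\h(G(\zeta_{\bfb}))\le C\deg(\zeta_{\bfb})+Cd^{n-1}\log d.
\]
This gives the second statement.
\end{proof}

Consider the rational functions $t_{l}=f_{l}/G$. Outside $Z(G)$, the system $\bff^{\bfb}$ takes the form
\begin{equation}\label{eq:t}
t_{l}=-x^{b^{(l)}},\qquad l=1,\dots,n.
\end{equation}

\begin{lemma}\label{lem:degree}
The functions $t_{1},\dots,t_{n}$ are algebraically independent, and the degree $D=[\Q(x):\Q(t)]$ is at most $(2nd)^{n}$. Each neighbor has at most $D+Crd^{n-1}$ isolated solutions outside $Z(G)$.
\end{lemma}

\begin{proof}
The function $G^{n+1}\Jac(t_{1},\dots,t_{n})$ is the determinant of the square matrix with rows $(G,\mathrm{d}G)$ and $(f_{l},\mathrm{d}f_{l})$. Modulo $(f_{1},\dots,f_{n-1},G)$ it equals $\pm f_{n}\Jac(f_{1},\dots,f_{n-1},G)$. This is nonzero in the discrete valuation ring $\cR_{\fm}/(f_{1},\dots,f_{n-1},G)$, since $\cR_{\fm}/I$ is finite. So the $t_{l}$ are algebraically independent.

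Let $V\subset\P^{n}\times\P^{n}$ be the closure of the graph of $t$, and let $H_{1},H_{2}$ be the two hyperplane classes. Then $V\cdot H_{2}^{n}=D$ and, by B\'ezout's inequality, $V\cdot H_{1}^{j}H_{2}^{n-j}\le(2nd)^{n-j}$. The equations \eqref{eq:t} define divisors of class $nrH_{1}+H_{2}$ after homogenization. Their isolated common points on $V$ number at most
\[
V\cdot(nrH_{1}+H_{2})^{n}\le D+Crd^{n-1},
\]
see \cite[\S12.2]{Ful98}.
\end{proof}

Set $\theta=d^{-\alpha}$ and $J=\lceil d^{n-1+4\alpha}\rceil$. Call $\bfb$ \emph{deficient} if it is regular and
\[
\deg(\zeta_{\bfb})\le(1-\theta)D.
\]
The key point is that one polynomial of controlled width vanishes on all the deficient orbits.

\begin{lemma}\label{lem:aux}
There is a nonzero $\Phi\in\cR$ of width at most $CJd$ such that $\Phi(\zeta_{\bfb})=0$ for every deficient $\bfb$.
\end{lemma}

\begin{proof}
Adjoining $x_{1},\dots,x_{n}$ to $\Q(t)$ one at a time, we obtain a basis $x^{m}$, $m\in M$, of $\Q(x)$ over $\Q(t)$ with $\#M=D$ and $|m|\le D$. We look for $\Phi$ in the form
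\[
\Phi=G^{J}\sum_{m\in M}\ \sum_{j}\gamma_{m,j}\,x^{m}\,t_{1}^{j_{1}}\cdots t_{n}^{j_{n}},\qquad\gamma_{m,j}\in\Z,
\]
where $j\in\N^{n}$ satisfies $j_{1}+\dots+j_{n}\le J$. There are $\Lambda=D\binom{J+n}{n}$ coefficients. Any such $\Phi$ belongs to $\cR\cap I^{J}$ and has width at most $D+Jd\le CJd$. It is nonzero unless all its coefficients $\gamma_{m,j}$ vanish.

Put $U=\lfloor\theta J/(4n)\rfloor$. The ideal $I$ has $n+1$ generators, so $I^{i}/I^{i+1}$ is generated over $\cR_{\fm}/I$ by $\binom{i+n}{n}$ elements. Hence
\[
\log\#(I^{J}/I^{J+U})\le sU\binom{J+U+n}{n}.
\]
Define $L$ so that the right-hand side equals $L\Lambda$. Then
\begin{equation}\label{eq:L}
L\le\frac{sU}{D}\Big(1+\frac{U}{J}\Big)^{n}\le\frac{sU}{D}\Big(1+\frac{\theta}{2}\Big).
\end{equation}
There are more than $\exp(L\Lambda)$ choices of integers $0\le\gamma_{m,j}\le\exp(L)$. Two of them give the same class in $I^{J}/I^{J+U}$. Their difference yields a nonzero $\Phi\in I^{J+U}$ with $|\gamma_{m,j}|\le\exp(L)$.

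Let $\bfb$ be deficient. Write $\zeta=\zeta_{\bfb}$, $k=\deg(\zeta)$ and $y=\Phi(\zeta)/G(\zeta)^{J}$, and suppose that $y\ne0$. By \eqref{eq:local} we have $y\in G(\zeta)^{U}\cO_{\bfb}$, and so \eqref{eq:liouville} gives
\begin{equation}\label{eq:lower}
sU\le k\h(y).
\end{equation}
On the other hand, \eqref{eq:t} shows that $y$ is the value at $\zeta$ of the Laurent polynomial
\[
\sum_{m,j}(-1)^{j_{1}+\dots+j_{n}}\gamma_{m,j}\,x^{m+j_{1}b^{(1)}+\dots+j_{n}b^{(n)}},
\]
whose width is at most $D+rJ\le Cd^{n}$. By \eqref{eq:eval} and \eqref{eq:size},
\[
k\h(y)\le kL+k\log\Lambda+Cd^{n}k\h(\zeta)\le kL+Cd^{2n-1}\log d.
\]
Since $k\le(1-\theta)D$, the bound \eqref{eq:L} gives $kL\le(1-\theta/2)sU$. Combining these estimates with \eqref{eq:lower}, we get
\[
\theta sU\le Cd^{2n-1}\log d.
\]
But $\theta sU\ge c\,\theta^{2}sJ\ge cd^{2n-1+\alpha}$. This is a contradiction for large $d$, and so $y=0$.
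\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
If $\bfb$ is regular and not deficient, Lemma \ref{lem:degree} shows that the isolated solutions outside $Z(G)$ that are not conjugate to $\zeta_{\bfb}$ number at most $\theta D+Crd^{n-1}\le C_{0}d^{n-\alpha}$. In view of Lemma \ref{lem:regular}, it remains to count the deficient elements.

Let $\bfb$ be deficient. For $0\le l\le n$, let $V_{l}$ be the $\Q$-irreducible component of $Z(f_{1}^{\bfb},\dots,f_{l}^{\bfb})$ through $\zeta_{\bfb}$. Since $\zeta_{\bfb}$ is simple, $V_{l}$ is unique and has codimension $l$. Thus $V_{0}=\T$, and $V_{n}$ is the orbit of $\zeta_{\bfb}$. This orbit consists of isolated points of $V_{l}\cap Z(f_{l+1}^{\bfb},\dots,f_{n}^{\bfb})$. By B\'ezout's inequality and Lemma \ref{lem:regular},
\begin{equation}\label{eq:Vl}
\deg(V_{l})\ge\deg(\zeta_{\bfb})\,(2nd)^{l-n}\ge cd^{l-\alpha}.
\end{equation}
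The polynomial $\Phi$ of Lemma \ref{lem:aux} vanishes on $V_{n}$ but not on $V_{0}$. Define the \emph{level} of $\bfb$ as the least $l$ such that $\Phi$ vanishes on $V_{l}$.

Fix $l$ and $b^{(1)},\dots,b^{(l-1)}$. Let $Y$ be the union of the components of $Z(f_{1}^{\bfb},\dots,f_{l-1}^{\bfb})$ of codimension $l-1$ on which $\Phi$ does not vanish identically. Then $Y\cap Z(\Phi)$ has pure codimension $l$, if it is not empty, and degree at most $CJd^{l}$. For every deficient $\bfb$ of level $l$ with these first $l-1$ entries, $V_{l}$ is one of its $\Q$-irreducible components. By \eqref{eq:Vl}, there are at most $CJd^{\alpha}$ possibilities for $V_{l}$.

The variety $V_{l}$ determines $b^{(l)}$. Indeed, if it also arose from an element with $l$-th entry $b'\ne b^{(l)}$, then $G\cdot(x^{b^{(l)}}-x^{b'})$ would vanish at $\zeta_{\bfb}$. This is impossible, because $G(\zeta_{\bfb})\ne0$ and the two monomials are distinct modulo $\fm$.

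Summing over $l$ and over the other entries of $\bfb$, we find that the proportion of deficient elements in $B^{n}$ is at most
\[
CJd^{\alpha}/N\le Cd^{-1+5\alpha+4n\alpha}\le Cd^{-1/2},
\]
by the choice of $\alpha$ in \eqref{eq:param}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We now pass from the neighbors of a random system to the system itself, by a double counting argument.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cE$ be the set of systems that have no simple solution $\zeta$ with the property stated in Proposition \ref{prop:gap}. Propositions \ref{prop:prime} and \ref{prop:gap} give
\begin{equation}\label{eq:avg}
\sum_{\bfb\in B^{n}}\Prob(\bff^{\bfb}\in\cE)\le Cd^{-\alpha/(2n)}N^{n}.
\end{equation}

For $\bfb\in B^{n}$, let $\cE_{\bfb}^{-}$ be the set of systems in which, for every $l$, the coefficients of $f_{l}$ at the exponents $b^{(l)}$, $b^{(l)}+\bfe_{1}$, $b^{(l)}+2\bfe_{1}$ are $(u+\delta,u+\delta,u)$. Define $\cE_{\bfb}^{+}$ in the same way with $(u,u,u+\delta)$. By \eqref{eq:G}, the map $\bff\mapsto\bff^{\bfb}$ is a bijection from $\cE_{\bfb}^{-}$ to $\cE_{\bfb}^{+}$. It multiplies probabilities by the constant $(\nu(u)/\nu(u+\delta))^{n}$. Therefore
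\[
\Prob(\bff\in\cE\cap\cE_{\bfb}^{+})\le C\Prob(\bff^{\bfb}\in\cE).
\]
The triples of exponents attached to distinct elements of $B$ are disjoint. So the number of $\bfb$ with $\bff\in\cE_{\bfb}^{+}$ is a product of $n$ binomial variables with parameters $N$ and $\nu(u)^{2}\nu(u+\delta)$. By Chebyshev's inequality, it is at least $cN^{n}$ except with probability $O(1/N)$. Summing over $\bfb$ and using \eqref{eq:avg}, we deduce that
\[
cN^{n}\big(\Prob(\bff\in\cE)-C/N\big)\le Cd^{-\alpha/(2n)}N^{n}.
\]
Hence $\Prob(\bff\in\cE)\le Cd^{-\alpha/(2n)}=Cd^{-1/(40n^{2})}$.

Suppose that $\bff\notin\cE$ and that $\bff$ satisfies the conclusion of Proposition \ref{prop:small} with $\beta=\alpha/2$. Then all its solutions are isolated and lie outside $Z(G)$. There is a simple solution $\zeta$ such that at most $C_{0}d^{n-\alpha}$ solutions are not conjugate to it. But every Galois orbit of solutions has at least $d^{n-\alpha/2}$ elements. So, for large $d$, every solution is conjugate to $\zeta$ and is therefore simple. Since $Z(\bff)$ is finite, these are also all the complex solutions.
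\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:signs}]
After dehomogenizing and multiplying by a monomial, the supports satisfy \eqref{eq:supp} with $\sigma=1/(3n)$ for large $d$. So Theorem \ref{thm:main} applies to the solutions in the torus.

The complement of the torus in $\P^{n}$ is covered by the standard affine charts of the coordinate hyperplanes. On each chart, the forms restrict to $n$ independent polynomials of degree $d$ in $n-1$ variables with random signs. By the theorem of Kozma and Zeitouni \cite{KZ13}, such polynomials have a common zero with probability $O(1/d)$. Hence, with the stated probability, all common zeros of the $F_{l}$ lie in the torus, are simple and are conjugate. By B\'ezout's theorem there are $d^{n}$ of them.

In this event, the subscheme $X$ defined by $F_{1},\dots,F_{m}$ is a complete intersection. Each of its $\Q$-irreducible components meets the remaining hypersurfaces, and so contains the whole orbit. Since $X$ is smooth at the points of the orbit, it is irreducible and generically reduced. Being a complete intersection, it is integral.
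\end{proof}

\begin{remark}
Proposition \ref{prop:small} and \eqref{eq:size} show that, for any $\beta>0$ and with probability tending to $1$, the orbit in Theorem \ref{thm:main} has height at most $d^{-1+\beta}$ and lies in no proper algebraic subgroup of the torus. Thus Bilu's theorem \cite{Bil97} applies to it. For typical integer systems, the equidistribution found in \cite{DGS14} is therefore that of a single Galois orbit of small height.
\end{remark}

\end{document}
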